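\documentclass{amsbook}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,array,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fF}{\mathfrak F}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Der}{\operatorname{Der}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
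\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\begin{document}
\title{A Deligne--Drinfeld theorem in genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute a graded Grothendieck--Teichm\"uller Lie algebra for each of the two complex elliptic curves with extra automorphisms, marked at the fixed points of an automorphism of order three or four. It is free, with one generator for each non-vanishing Eisenstein--Kronecker series at a non-zero fixed point. Its complexification is the Lie algebra through which real Hodge theory acts on the fundamental group of the punctured curve. This bounds the dimensions of the corresponding spaces of periods, with no input from algebraic $K$-theory. The proof reduces one isogeny relation modulo the ramified prime.

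\bigskip
\noindent\textit{\textbf{R\'esum\'e (Un th\'eor\`eme de Deligne--Drinfeld en genre un).}} --- Nous calculons une alg\`ebre de Lie de Grothendieck--Teichm\"uller gradu\'ee pour chacune des deux courbes elliptiques ayant des automorphismes suppl\'ementaires. Elle est libre, et sa complexifi\'ee co\"\i ncide avec l'alg\`ebre de Lie de Hodge du groupe fondamental de la courbe \'epoint\'ee. Nous en d\'eduisons une majoration de la dimension des espaces de p\'eriodes correspondants.
\end{abstract}

\maketitle
\tableofcontents

\chapter*{Introduction}

Two Drinfeld associators with the same coupling constant differ by an element of a pro-unipotent group. Its graded Lie algebra $\grt_1$ was defined in \cite{Dr} by means of configuration spaces of the plane. The structure of $\grt_1$ is now known, and the answer has two halves.
\begin{itemize}
\item[(a)] Hodge theory provides elements $\sigma_3,\sigma_5,\dots$, detected by odd zeta values, and they generate a free Lie algebra. This is Brown's theorem \cite{Br}.
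\item[(b)] There are no other elements: the associator equations imply all motivic relations between multiple zeta values. This half of the Deligne--Drinfeld conjecture was proved in 2026 by OpenAI \cite{OAI}; see also \cite{Wi,ES}.
\end{itemize}
When the point $-1$ is removed as well, (a) is due to Deligne \cite{De10}, and (b) to Hirose--Sato \cite{HS} and Hirose \cite{Hi}.

\medskip

In genus one, Enriquez defined elliptic associators \cite{En}, building on the universal KZB connection \cite{CEE}. Calaque and Gonzalez defined ellipsitomic associators \cite{CG}, for which the curve is punctured at a finite subgroup. Both notions come with Grothendieck--Teichm\"uller groups. As far as we know, no such group has been determined in positive genus.

For a generic curve, Enriquez conjectured a set of generators, and cusp forms impose relations between them \cite{Po,HM}. For curves with complex multiplication, the depth two part was studied by Goncharov \cite{Go} and Malkin \cite{Ma}. Ishii \cite{Is} studies the $\ell$-adic Lie algebra of a once-punctured curve with complex multiplication, and expects it to be free when the curve has extra automorphisms. Even an upper bound on the arithmetic side is a difficulty here. In genus zero it comes from Borel's computation of $K$-groups, which has no known analogue for Hecke characters.

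\medskip

This paper proves analogues of both (a) and (b) for two elliptic curves. Let $\epsilon$ be a root of unity of order $w\in\{3,4\}$, let $E=\C/\Z[\epsilon]$, let $\Gamma\subset E$ be the group of fixed points of $\epsilon$, and let $P\in\Gamma-\{0\}$. To the maps that forget points of a configuration on $E$ we add those provided by complex multiplication. The essential one sends $z\in E-\Gamma$ to the configuration $(0,z,\epsilon z)$. We write $\grt_E$ for the Lie algebra of derivations of elliptic braid Lie algebras that are compatible with these maps (Definition \ref{def:grt}). It is defined over $K=\Q(\epsilon)$, by linear equations.

\begin{theorem*}[Theorem \ref{thm:main}]
The bigraded Lie algebra $\grt_E$ is free, with one generator $\sigma_{p,q}$ of bidegree $(p+1,q+1)$ for each pair $p,q\geq0$ such that $p\equiv q \bmod w$.
\end{theorem*}

\begin{theorem*}[Corollary \ref{cor:hodge}]
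The Lie algebra $\grt_E\otimes\C$ coincides with the Hodge Lie algebra of $\pi_1(E-\{0\},P)$, which is therefore free. The real periods of this fundamental group, in a given bidegree, span a $K$-vector space of dimension at most that of $\grt_E$ in this bidegree.
\end{theorem*}

It follows that our choice of equations is immaterial, in the following sense: every solution extends, over $\C$, to all smooth varieties and all maps between them. In particular it extends to all ellipsitomic configuration spaces of $E$. The table shows where these results stand.

\begin{center}
\begin{tabular}{|c|l|l|l|l|}
\hline
gen. & curve & marked points & freeness & upper bound \\ \hline
$0$ & $\C^\times$ & $1$ & \cite{Br} & \cite{OAI} \\ \hline
$0$ & $\C^\times$ & $\pm1$ & \cite{De10} & \cite{HS,Hi} \\ \hline
$1$ & $j=0$ & $\Gamma\simeq\Z/3\Z$ & this paper & this paper \\ \hline
$1$ & $j=1728$ & $\Gamma\simeq\Z/2\Z$ & this paper & this paper \\ \hline
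$1$ & generic & $0$ & false \cite{Po} & conjectured in \cite{En} \\ \hline
\end{tabular}
\end{center}

\section*{Description of the paper}
Chapter 1 sets up the depth filtration on elliptic braid Lie algebras. In Chapter 2 we define $\grt_E$ and attach to each of its elements a symbol, which is a pair of Lie polynomials subject to one equation. Chapter 3 is the heart of the paper. It reduces this equation modulo powers of $\epsilon-1$, and shows that the reduced symbols involve only $\epsilon$-invariant letters. In Chapter 4 we obtain the generators from Hodge theory and finish the proofs.

Several ideas come from genus zero. That an isogeny acts as a $p$-adic contraction, so that a twisted bracket reduces to a free one, is the mechanism of \cite{De10}. Hirose and Sato \cite{HS} eliminated unwanted letters by means of a one-parameter family of colliding points. Extra equations attached to symmetric loci go back to \cite{LNS}. Bounding a Grothendieck--Teichm\"uller Lie algebra by embedding its reduction in a free Lie algebra is the strategy of \cite{OAI,Wi}. We use none of the theorems of these papers.

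\chapter{Background material on elliptic braid Lie algebras}

In this chapter $E$ is a complex elliptic curve and $K$ is a subfield of $\C$.

\section{Configuration spaces}

For $n\geq2$, let $C_n$ be the space of configurations $(z_0,\dots,z_{n-1})$ of distinct points of $E$, modulo translations. Thus $C_2=E-\{0\}$. Let $\ft_n$ be the Lie $K$-algebra with generators $x_a$, $y_a$ and $t_{ab}=t_{ba}$, for distinct labels $a,b\in\{0,\dots,n-1\}$, and relations
\begin{gather*}
\textstyle\sum_ax_a=\sum_ay_a=0,\qquad [x_a,x_b]=[y_a,y_b]=0,\qquad [x_a,y_b]=t_{ab},\\
[x_c,t_{ab}]=[y_c,t_{ab}]=0\qquad(a,b,c\text{ distinct}).
\end{gather*}
It is denoted $\bar\ft_{1,n}$ in \cite{CG}. The relations imply that $x_a+x_b$ and $y_a+y_b$ commute with $t_{ab}$, and that the $t_{ab}$ satisfy the infinitesimal braid relations. We give $x_a$, $y_a$, $t_{ab}$ the bidegrees $(1,0)$, $(0,1)$, $(1,1)$. The \emph{weight} is the total degree.

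For $r\geq1$, let $\ff_r$ have generators $x,y$ and $r$ further generators $s_a$ of bidegree $(1,1)$, with the single relation $[x,y]=-\sum_as_a$. We identify $\ft_2$ with $\ff_1$ through $x=x_1$, $y=y_1$ and $t=t_{01}$.

We use two standard facts \cite{Be,NTU,CEE}.
\begin{itemize}
\item The Malcev Lie algebras of $C_n$, and of $E$ minus $r$ points, have $\ft_n$ and $\ff_r$ as their associated graded for the weight filtration. The elements $t_{ab}$ and $s_a$ are the classes of small loops around the missing divisors.
\item For $n\geq3$, forgetting the point $c$ gives a surjection $\pr_c:\ft_n\to\ft_{n-1}$. Its kernel is identified with $\ff_{n-1}$ through $x=x_c$, $y=y_c$ and $s_a=t_{ac}$.
\end{itemize}
Doubling a point $a\neq c$ gives a section $\Delta_a$ of $\pr_c$. It sends $x_a$, $y_a$, $t_{ab}$ to $x_a+x_c$, $y_a+y_c$, $t_{ab}+t_{cb}$ and fixes the other generators. Its image commutes with $t_{ac}$.

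\section{The depth filtration}

Let $\fg$ be $\ft_n$ or $\ff_r$. Let $D^1$ be its part of weight at least $2$, which is the ideal generated by the $t_{ab}$ or by the $s_a$. Put $D^{d+1}=[D^1,D^d]$. The abelian Lie algebra $V=\fg/D^1$ acts by derivations on
\[
\gr\fg=\bigoplus_{d\geq1}D^d/D^{d+1}.
\]
We write $\fp_n=\gr\ft_n$ and $L=\fp_2$. A bar over a map will denote the induced map on $\gr$.

For a monomial $m=x^py^q$, define \emph{letters} of depth one by
\[
s_a[m]=x^py^q\cdot s_a,\qquad t_{ab}[m]=x_b^py_b^q\cdot t_{ab}.
\]
They generate $\gr\fg$, and $t_{ba}[m]=(-1)^{p+q}t_{ab}[m]$. We collect them in generating series such as
\[
t_{ab}(\xi)=\sum_{m=x^py^q}\frac{\xi_1^p\xi_2^q}{p!\,q!}\,t_{ab}[m],\qquad \xi=(\xi_1,\xi_2).
\]
Coefficients of such series are always taken with respect to divided powers. Applying the exponential of a formal element of $V$ to the braid relations gives
\begin{equation}\label{eq:braid}
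[t_{ab}(\xi),\,t_{ac}(\xi+\eta)+t_{bc}(\eta)]=0=[t_{bc}(\eta),\,t_{ab}(\xi)+t_{ac}(\xi+\eta)].
\end{equation}
Letters with disjoint pairs of labels commute.

\begin{lemma}\label{lem:gr}
\begin{itemize}
\item[(i)] The Lie algebra $\gr\ff_r$ is free on the letters $s_a[m]$.
\item[(ii)] Let $n\geq3$ and let $\ff$ be the kernel of $\pr_c$. Then $D^d\ft_n\cap\ff=D^d\ff$, and $\fp_n=\fb_c\ltimes\fF_c$. Here $\fF_c=\gr\ff$, and $\fb_c$ is generated by the letters not involving $c$. The subalgebra $\fb_c$ is the kernel of $x_c$, is killed by $y_c$, and maps isomorphically onto $\fp_{n-1}$.
\item[(iii)] We have $H^0(V,\gr\fg)=H^1(V,\gr\fg)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The Lie algebra $\ff_r$ is free on $x$, $y$ and all but one of the $s_a$. Lazard elimination of $x$, then of $y$, shows that $D^1$ is free on the elements $\ad_y^q\ad_x^ps_a$. This proves (i). Consequently the depth $d$ part of $\gr\ff_r$ is a direct summand of a sum of copies of $K[x,y]^{\otimes d}$, which is a free $K[x,y]$-module for the diagonal action. So $x$ acts injectively, and the Koszul complex gives (iii) for $\ff_r$.

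For (ii), the elements of $\ft_n$ acting trivially on $D^1\ff/D^2\ff$ form an ideal. It contains the $t_{ac}$. It also contains $t_{ab}$ for $a,b\neq c$, since this element commutes with $x_c,y_c$ and sends each $t_{a'c}$ into $D^2\ff$. So it contains $D^1\ft_n$. Hence, in
\[
D^1\ft_n=\Delta_a(D^1\ft_{n-1})\ltimes D^1\ff,
\]
the first factor acts trivially on the abelianization of the second. The lower central series is therefore the direct sum of those of the factors. This gives the first claim and an exact sequence $0\to\fF_c\to\fp_n\to\fp_{n-1}\to0$. Now $\fb_c$ surjects onto $\fp_{n-1}$ and is killed by $x_c,y_c$, whereas $x_c$ is injective on $\fF_c$. This proves (ii).

Iterating (ii) writes $\fp_n$ as a direct sum of $V$-modules. On each of them some subalgebra $\langle x_c,y_c\rangle$ of $V$ has vanishing $H^0$ and $H^1$. The Hochschild--Serre spectral sequence gives (iii) for $\ft_n$.
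\end{proof}

For $F\in L$ we write $F(t_{ab})$, or $F(s_a)$, for the result of substituting $t_{ab}[m]$, or $s_a[m]$, for each letter $t[m]$.

\section{Leading terms of derivations}

For $d\geq0$, let $\Der^d$ be the space of derivations of $\fg$ with image in $D^{d+1}$. Every derivation of positive weight lies in $\Der^0$. An element $\theta\in\Der^d$ sends $D^e$ to $D^{e+d}$. It induces a derivation $\bar\theta$ of $\gr\fg$ which raises depth by $d$ and commutes with $V$.

Call a weight-preserving morphism $f:\fg\to\fg'$ \emph{transverse} if no non-zero element of $\gr\fg'$ is killed by $f(V)$. Surjections are transverse, by Lemma \ref{lem:gr}(iii).

\begin{lemma}\label{lem:der}
Let $\theta\in\Der^d(\fg)$.
\begin{itemize}
\item[(i)] If $\bar\theta=0$, then $\theta\in\Der^{d+1}+\ad D^{d+1}$.
\item[(ii)] Let $f:\fg\to\fg'$ be transverse, let $\theta'\in\Der^d(\fg')$, and suppose that $\theta'f-f\theta=\ad(\lambda)f$ with $\lambda\in D^1$. Then $\lambda\in D^{d+1}$ and $\bar\theta'\bar f=\bar f\bar\theta$.
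\end{itemize}
\end{lemma}

\begin{proof}
In (i), $\theta$ sends $D^1$ to $D^{d+2}$, so it induces a $1$-cocycle $V\to D^{d+1}/D^{d+2}$. This is a coboundary by Lemma \ref{lem:gr}(iii). In (ii), we have $[\lambda,f(\fg)]\subset D^{d+1}$. If $\lambda\notin D^{d+1}$, its leading term is killed by $f(V)$, which is excluded. So $\ad(\lambda)$ raises depth by $d+1$.
\end{proof}

\chapter{The Grothendieck--Teichm\"uller Lie algebra of a curve with extra automorphisms}

From now on $\epsilon$ is a root of unity of order $w\in\{3,4\}$. We put
\[
\OO=\Z[\epsilon],\qquad K=\Q(\epsilon),\qquad E=\C/\OO,\qquad \varpi=\epsilon-1.
\]
The element $\varpi$ is prime, and $\bar\varpi$ is an associate of it. Its norm $N$ equals $3$ if $w=3$, and $2$ if $w=4$. The kernel $\Gamma$ of $\varpi$ on $E$ has $N$ elements. We fix $P\in\Gamma-\{0\}$.

\section{The tower}

Choose the basis $x,y$ of $H_1(E,K)$ so that $c\in\OO$ acts by $c$ on $x$ and by $\bar c$ on $y$. The bigrading of $\ft_n$ is then the one by Hodge types. For $c\in\OO$ we write $c\xi=(c\xi_1,\bar c\xi_2)$, and $m(c)=c^p\bar c^q$ if $m=x^py^q$. The coefficients of $t(c\xi)$ are thus the $m(c)t[m]$. A monomial, or a letter, is \emph{invariant} if $m(\epsilon)=1$, that is if $p\equiv q\bmod w$.

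Let $\ff_\Gamma$ be the Lie algebra of $Y=E-\Gamma$, with generators $x$, $y$ and $s_\gamma$ for $\gamma\in\Gamma$. We consider three maps, and use the same names for the induced morphisms of Lie algebras.

\smallskip
\noindent\emph{The map $e:C_2\to C_N$.} If $N=2$ it is the identity. If $N=3$ it is $z\mapsto(0,z,-\epsilon z)$, which makes sense because $1+\epsilon$ is a unit. In that case
\[
e(x)=x_1-\epsilon x_2,\qquad e(y)=y_1-\bar\epsilon y_2,\qquad e(t)=t_{01}+t_{02}+t_{12}.
\]
In both cases the configuration $e(P)$ is an enumeration of $\Gamma$ which begins with $0,P$.

\smallskip
\noindent\emph{The inclusion of $Y$ in $C_{N+1}$}, as the fibre over $e(P)$. It identifies $\ff_\Gamma$ with the kernel of $\pr_N$, with $s_0=t_{0N}$ and $s_P=t_{1N}$.

\smallskip
\noindent\emph{The map $j:Y\to C_3$}, given by $z\mapsto(0,z,\epsilon z)$. Here $j(x)=x_1+\epsilon x_2$ and $j(y)=y_1+\bar\epsilon y_2$. Near $z=0$ all three points collide, while near $\gamma\neq0$ only the last two do. So $j(s_0)=t_{01}+t_{02}+t_{12}$, and $j(s_\gamma)=t_{12}$ for $\gamma\neq0$. It follows that
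\begin{equation}\label{eq:j}
\bar j\,s_0(\xi)=t_{01}(\xi)+t_{02}(\epsilon\xi)+t_{12}(\varpi\xi),\qquad
\bar j\,s_\gamma(\xi)=t_{12}(\varpi\xi)\quad(\gamma\neq0).
\end{equation}

The morphisms $e$ and $j$ are transverse. Indeed, for $c\neq0,1$, the element $x_1+cx_2$ acts on the three families of letters of $\fp_3$ as multiplication by $x$, $cx$ and $(c-1)x$. By Lemma \ref{lem:gr}, $\fp_3=\fb_2\oplus\fF_2$ embeds in a sum of tensor products of these families. On each such product the element acts as multiplication by a non-zero linear form.

\section{Symmetries}

For a morphism $f$ and derivations $\theta,\theta'$, we write $\theta'f\sim f\theta$ if $\theta'f-f\theta=\ad(\lambda)f$ for some $\lambda$. When $\theta$ and $\theta'$ have weight $k$, we take $\lambda$ of weight $k$.

\begin{definition}\label{def:grt}
A \emph{symmetry} of weight $k\geq2$ is a sequence of derivations $\theta_n$ of $\ft_n$, for $n\geq2$, which raise weight by $k$ and satisfy the following conditions.
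\begin{itemize}
\item[(C)] We have $\theta_{n'}f\sim f\theta_n$ for every map $f:\ft_n\to\ft_{n'}$ that forgets and relabels points. Moreover $\theta_2(t)\in[\ft_2,t]$.
\item[(B)] We have $\theta_Ne=e\theta_2$ and $\theta_N\pr_N=\pr_N\theta_{N+1}$.
\item[(I)] We have $\theta_3j\sim j\theta_\Gamma$, where $\theta_\Gamma$ is the restriction of $\theta_{N+1}$ to $\ff_\Gamma$.
\end{itemize}
A symmetry is \emph{trivial} if $\theta_2=0$, $\theta_N=0$ and all $\theta_n$ are inner. Symmetries span a bigraded Lie algebra in which the trivial ones span an ideal. We denote the quotient by $\grt_E$.
\end{definition}

Condition (C) is the compatibility with configuration spaces that underlies the elliptic Grothendieck--Teichm\"uller Lie algebra of \cite{En}. Condition (B) says that $\theta_2$ and $\theta_N$ are based at $P$ and $e(P)$. It implies that $\theta_{N+1}$ preserves $\ff_\Gamma$, so that $\theta_\Gamma$ acts on the ellipsitomic space $Y$. Condition (I) is the isogeny relation. Adding an element of $\ad\ff_\Gamma$ to $\theta_{N+1}$ does not change the class of a symmetry.

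\begin{lemma}\label{lem:levelone}
Let $(\theta_n)$ be a symmetry such that $\theta_2$ differs from some $\vartheta_2\in\Der^d$ by an inner derivation. Then each $\theta_n$ differs from some $\vartheta_n\in\Der^d$ by an inner derivation. If $\bar\vartheta_2(t)=F$, then $\bar\vartheta_n(t_{ab})=F(t_{ab})$.
\end{lemma}

\begin{proof}
Suppose that $\theta_n$ has a representative $\vartheta_n\in\Der^{d'}$ with $d'\leq d$; this holds for $d'=0$. The element $\bar\vartheta_n(t_{ab})$ is killed by $x_c$ for all $c\neq a,b$. By repeated use of Lemma \ref{lem:gr}(ii), it equals $F'(t_{ab})$ for some $F'\in L$. Apply Lemma \ref{lem:der}(ii) to the map remembering the points $a,b$. It shows that $F'=F$ if $d'=d$, and that $F'=0$ if $d'<d$. In the latter case $\bar\vartheta_n=0$, and Lemma \ref{lem:der}(i) allows us to increase $d'$.
\end{proof}

In particular, a symmetry with $\theta_2=0$ is trivial. Indeed, taking $d$ large compared with the weight shows that all $\theta_n$ are inner. Then $\theta_Ne=0$ forces $\theta_N=0$, since $e$ is transverse. So \emph{the map $\theta\mapsto\theta_2$ is injective on $\grt_E$}.

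\section{Symbols}

A symmetry $\theta$ has \emph{depth at least $d$} if
\[
\theta_2=\vartheta_2+\ad k_2,\qquad\text{with }\vartheta_2\in\Der^d\text{ and }k_2\in D^d.
\]
Every symmetry has depth at least $1$, by Lemma \ref{lem:der}(i), because $\theta_2(t)\in D^2$. The filtration by depth is finite in each weight.

By Lemma \ref{lem:der}(ii) for the identity map, $\bar\vartheta_2$ and the class $\kappa\in D^d/D^{d+1}$ of $k_2$ depend only on $\theta$. By (C) we have $\vartheta_2(t)=[\lambda,t]$ for some $\lambda$. The centralizer of $t$ in the free Lie algebra $L$ is $Kt$. So in weight $k\geq3$ we have $\lambda\in D^d$, and
\[
\bar\vartheta_2(t)=[h,t]
\]
for a unique $h\in L$ of depth $d$ and weight $k$. In weight $2$ we have $\lambda\in Kt$, and we put $h=0$.

We call $(h,\kappa)$ the \emph{symbol} of $\theta$ in depth $d$. By Lemma \ref{lem:der}(i), it vanishes exactly when $\theta$ has depth at least $d+1$. Depths add under brackets, and the second component of the symbol of $[\theta,\theta']$ is
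\begin{equation}\label{eq:bracket}
[\kappa,\kappa']+\bar\vartheta_2(\kappa')-\bar\vartheta_2'(\kappa).
\end{equation}

Put $\fF=\gr\ff_\Gamma$, and view $\fp_N$ as the subalgebra $\fb_N$ of $\fp_{N+1}=\fb_N\ltimes\fF$. Define a linear map
\[
\Pi:L\to\fF,\qquad \Pi\kappa=\bar e\kappa-\bar\Delta_1\bar e\kappa.
\]
Since the image of $\Delta_1$ commutes with $s_P$, we have $[\bar e\kappa,s_P]=[\Pi\kappa,s_P]$. Forgetting all points but $0$ and $N$ shows that
\begin{equation}\label{eq:Pi}
\Pi\kappa=-\kappa(s_0)\quad\text{modulo the ideal generated by the letters }s_\gamma[m],\ \gamma\neq0.
\end{equation}

\begin{proposition}\label{prop:equation}
Let $(h,\kappa)$ be a symbol, and put $h_P=h(s_P)+\Pi\kappa$. Then
\begin{equation}\label{eq:main}
[\,\bar j h_P-h(t_{12}),\,t_{12}\,]=0\qquad\text{in }\fp_3.
\end{equation}
\end{proposition}

\begin{proof}
Write $\theta_n=\vartheta_n+\ad k_n$ with $\vartheta_n\in\Der^d$, by Lemma \ref{lem:levelone}. Condition (B) and Lemma \ref{lem:der}(ii) give
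\[
\pr_N(k_{N+1})\equiv k_N\equiv e(k_2)\pmod{D^{d+1}}.
\]
After adding an element of $\ff_\Gamma$ to $k_{N+1}$, we may therefore assume that $k_{N+1}$ lies in $D^d$ and has class $\bar e\kappa\in\fb_N$. This class is killed by $x_N$ and $y_N$. Hence $\theta_\Gamma$ maps $\ff_\Gamma$ into $D^{d+1}\ft_{N+1}\cap\ff_\Gamma=D^{d+1}\ff_\Gamma$. By Lemma \ref{lem:levelone},
\[
\bar\theta_\Gamma(s_P)=[h(s_P)+\bar e\kappa,s_P]=[h_P,s_P],\qquad \bar\vartheta_3(t_{12})=[h(t_{12}),t_{12}].
\]
Condition (I) and Lemma \ref{lem:der}(ii) give $\bar\vartheta_3\bar j=\bar j\bar\theta_\Gamma$. Evaluating on $s_P$ gives \eqref{eq:main}.
\end{proof}

\chapter{Reduction modulo the ramified prime}

Let $R$ be the localization of $\OO$ at $\varpi$. It is a discrete valuation ring with residue field $\mathbb F_N$. A subscript $R$ denotes the Lie $R$-subalgebra generated by the letters. The relations \eqref{eq:braid} have integer coefficients, so the semidirect product decompositions of Lemma \ref{lem:gr} hold over $R$. The maps $\bar e$, $\bar j$ and $\Pi$ are defined over $R$.

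The goal of this chapter is the following statement.

\begin{theorem}\label{thm:reduction}
Let $(h,\kappa)$ be a symbol with $\kappa\in L_R$. Then $h\in\varpi L_R$, and the reduction of $\kappa$ modulo $\varpi$ is a Lie polynomial in the invariant letters.
\end{theorem}

In weight $2$ we have $h=0$ and $\kappa\in Rt$, so there is nothing to prove. We assume that the weight is at least $3$.

\section{Contraction}

We decompose $\fp_3=\fc\ltimes\fF_0$ by forgetting the point $0$. Here $\fc$ is free on the $t_{12}[m]$, and $\fF_0$ is free on the $t_{01}[m]$ and $t_{02}[m]$. Project \eqref{eq:main} to $\fc$. The centralizer of $t_{12}$ in $\fc$ has weight $2$, so \eqref{eq:j} gives
\begin{equation}\label{eq:dist}
h=\varpi_*(h_P),\qquad\text{where }\varpi_*(s_\gamma[m])=m(\varpi)\,t[m].
\end{equation}

A Lie monomial of $\fF$ containing a letter with $m\neq1$ is sent by $\varpi_*$ into $\varpi L_R$. Any other monomial of weight at least $3$ is sent to a bracket of copies of $t$, hence to zero. So if $h$ and $\kappa$ both lie in $L_R$, then $h\in\varpi L_R$.

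Now assume only that $\kappa\in L_R$. Let $r\geq0$ be minimal with $\varpi^rh\in L_R$. Applying the above to $\varpi^r(h,\kappa)$ gives $\varpi^rh\in\varpi L_R$, so $r=0$. This proves the first claim of Theorem \ref{thm:reduction}. It also shows that $\kappa=0$ implies $h=0$.

\section{A linearized equation}

From now on all Lie algebras in this chapter are taken over $R$. We use the free generators of $\fF_0$ given by
\[
u(\xi)=t_{01}(\xi)+t_{02}(\xi),\qquad v(\xi)=t_{02}(\xi).
\]
Let $\fu$ be the free Lie algebra on the $u[m]$, and let $I\subset\fF_0$ be the ideal generated by the $v[m]$. By \eqref{eq:braid}, $I$ is an ideal of $\fp_3$. By Lazard elimination, $M=I/[I,I]$ is the free $U(\fu)$-module on the $v[m]$. We work in
\[
\fq=\fp_3/[I,I]=\fc\oplus\fu\oplus M,
\]
where the sum is one of $R$-modules. In $\fq$ the relations \eqref{eq:braid} read
\begin{align}
[t_{12}(\eta),v(\xi)]&=-u(\xi-\eta)\cdot v(\xi),\label{eq:tv}\\
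[t_{12}(\eta),u(\xi)]&=u(\xi)\cdot v(\xi+\eta)-u(\xi-\eta)\cdot v(\xi).\label{eq:tu}
\end{align}
In particular $t_{12}$ commutes with $\fu$. It acts on $M$ by the $U(\fu)$-linear map $\tau$ with $\tau v(\xi)=-u(\xi)\cdot v(\xi)$.

\begin{lemma}\label{lem:tau}
The map $\tau$ is injective. If $Z\in\tau M+\varpi^rM$ has zero coefficient on $v[1]$, then $Z\in\varpi^rM$.
\end{lemma}

\begin{proof}
The coefficient of $v[1]$ in $\tau\big(\sum_mg_m\cdot v[m]\big)$ is $-\sum_mg_mu[m]$. The algebra $U(\fu)$ is free on the $u[m]$. So this coefficient vanishes, or is divisible by $\varpi^r$, only if the same holds for all $g_m$.
\end{proof}

For $\kappa\in L_R$, let $\mu(\kappa)$ be the $M$-component of $\bar j\Pi\kappa$. The map $\mu$ is $R$-linear. If $(h,\kappa)$ is a symbol, then $\bar j(h(s_P))\in\fc$, and \eqref{eq:dist} shows that $\bar jh_P-h(t_{12})$ has zero $\fc$-component. So \eqref{eq:main} gives $\tau\mu(\kappa)=0$, that is
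\begin{equation}\label{eq:mu}
\mu(\kappa)=0.
\end{equation}

We shall compare $\mu$ with a Fox derivative. In the enveloping algebra write $\kappa=\sum_m\partial_m\kappa\;t[m]$, and view $\partial_m\kappa$ in $U(\fu)$ by replacing each letter $t[m']$ with $u[m']$. Put
\[
A_m=u[m]+(m(\epsilon)-1)\,v[m],\qquad B_m=m(\varpi)\,t_{12}[m].
\]
Then \eqref{eq:j} says that $\bar j s_0[m]=A_m+B_m$, and that $\bar js_\gamma[m]=B_m$ for $\gamma\neq0$. Evaluating $\kappa$ on the elements $A_m$ of $\fu\ltimes M$ gives $\kappa(A)=\kappa(u)+\partial\kappa$, where
\[
\partial\kappa=\sum_m(m(\epsilon)-1)\,\partial_m\kappa\cdot v[m].
\]
Note that $\partial\kappa$ has zero coefficient on $v[1]$.

\section{Two congruences}

Call a monomial \emph{even} if its degree is even.

\begin{lemma}\label{lem:congruences}
Let $\kappa\in L_R$.
\begin{itemize}
\item[(i)] We have $\mu(\kappa)+\partial\kappa\in\varpi\tau M+\varpi^2M$.
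\item[(ii)] If $w=4$ and $\kappa$ involves only even letters, then $\mu(\kappa)+\partial\kappa\in\varpi^2\tau M+\varpi^3M$.
\end{itemize}
\end{lemma}

\begin{proof}
The submodule $\fa=Rt_{12}+\fu+\varpi\fq$ is a subalgebra of $\fq$ containing all $A_m$ and $B_m$. For $r\geq1$, the submodule
\[
J_r=\varpi^r\tau M+\varpi^{r+1}\fq
\]
is an ideal of $\fa$. Indeed, $\tau M$ is stable under $t_{12}$ and $\fu$.

\smallskip
(i) We claim that $[B_m,A_{m'}]\in J_1$ for all $m,m'$.
\begin{itemize}
\item If $m=1$, then $B_m=t_{12}$ commutes with $u[m']$ and sends $\varpi M$ into $\varpi\tau M$.
\item If $m$ has degree one, then $B_m$ sends $\varpi M$ into $\varpi^2M$. The part of \eqref{eq:tu} which is linear in $\eta$ is the derivative along $\eta$ of $u(\xi)\cdot v(\xi)=-\tau v(\xi)$. Hence $[B_m,u[m']]\in\varpi\tau M$.
\item If $m$ has degree at least two, then $B_m\in\varpi^2\fq$.
\end{itemize}
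Modulo $J_1$, the element $\bar j\Pi\kappa$ is therefore the sum of two evaluations of $\Pi\kappa$. The first sends every $s_\gamma[m]$ to $B_m$, and its value lies in $\fc$. The second sends $s_0[m]$ to $A_m$ and the other letters to zero. Its value is $-\kappa(A)$, by \eqref{eq:Pi}. Taking $M$-components gives (i).

\smallskip
(ii) Now $N=2$ and $e$ is the identity. To distinguish the copy of $\fp_3$ that contains $\fF$ from the target of $\bar j$, write $b[m]$ for the letter $t_{01}[m]$ of the former. Then $\Pi\kappa=\kappa(b)-\kappa(b+s_0)$, and \eqref{eq:braid} gives
\[
[b(\xi),s_0(\eta)]=[s_0(\eta),s_P(\eta-\xi)],\qquad [b(\xi),s_P(\eta)]=[s_P(\eta),s_0(\eta+\xi)].
\]
Let $\fb^{\mathrm{ev}}$ be the free Lie algebra on the $b[m]$ with $m$ even. We claim that $\bar j$ extends to a morphism
\[
\phi:\fb^{\mathrm{ev}}\ltimes\fF\to\fa/J_2,\qquad \phi(b[1])=0,\qquad\phi(b[m])=-B_m\quad(m\neq1).
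\]
It suffices to check compatibility with the two displayed brackets. Let a superscript $(m)$ denote the partial derivative of a generating series indexed by $m$. Put $T(\eta)=\bar js_0(\eta)$. For even $m$ we have
\begin{align*}
\bar j[b[m],s_0(\eta)]&=\big[T(\eta),\,m(\varpi)\,t_{12}^{(m)}(\varpi\eta)\big],\\
\bar j[b[m],s_P(\eta)]&=\big[t_{12}(\varpi\eta),\,(m(\epsilon)-1)\,t_{02}^{(m)}(\epsilon\eta)+m(\varpi)\,t_{12}^{(m)}(\varpi\eta)\big].
\end{align*}
In the second line we used that $t_{12}(\varpi\eta)$ commutes with $t_{01}(\eta+\xi)+t_{02}(\epsilon\eta+\xi)$. This is \eqref{eq:braid}, because $\epsilon\eta=\eta+\varpi\eta$. For the same reason $t_{12}(\varpi\eta)$ commutes with $T(\eta)$, so both lines vanish when $m=1$.

If $m\neq1$ is even, then $m(\varpi)$ and $m(\epsilon)-1\in\{0,-2\}$ are divisible by $\varpi^2$. Hence $m(\varpi)t_{12}^{(m)}(\varpi\eta)\equiv B_m$ modulo $\varpi^3$. Since $t_{12}(\varpi\eta)\equiv t_{12}$ modulo $\varpi$, the term involving $t_{02}$ lies in $J_2$. The two lines are thus congruent to $[-B_m,\bar js_0(\eta)]$ and $[-B_m,\bar js_P(\eta)]$, which proves the claim.

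Now $\phi(\kappa(b))$ lies in the image of $\fc$. Moreover $\phi(b[m]+s_0[m])$ equals $A_m$ for even $m\neq1$, and $A_1+t_{12}$ for $m=1$. Modulo $J_2$, the element $t_{12}$ commutes with $A_m$ for every even $m$. So $\bar j\Pi\kappa\equiv-\kappa(A)$ modulo $\fc+J_2$. Taking $M$-components gives (ii).
\end{proof}

\section{End of the proof of Theorem \ref{thm:reduction}}

We need the following property of free Lie algebras over a field. If a letter occurs in a Lie polynomial, then some word of the polynomial ends with that letter. To see this, take a multihomogeneous component containing the letter, and order the alphabet so that this letter is the smallest. Expand the component in the Lyndon basis. The smallest Lyndon word that occurs is a word of the polynomial, and it begins with the letter. Finally, a homogeneous Lie polynomial is equal to its reversal up to sign.

Let $(h,\kappa)$ be a symbol with $\kappa\in L_R$. By \eqref{eq:mu} and Lemmas \ref{lem:congruences}(i) and \ref{lem:tau}, we have $\partial\kappa\in\varpi^2M$. So $\partial_m\kappa\equiv0$ modulo $\varpi$ whenever $m(\epsilon)-1$ has valuation one. Such letters do not occur in the reduction of $\kappa$. If $w=3$, these are all the non-invariant letters, and the proof is complete.

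If $w=4$, these are the letters of odd degree. We can therefore write $\kappa=\kappa_0+\varpi\kappa_1$, where $\kappa_0,\kappa_1\in L_R$ and $\kappa_0$ involves only even letters. Apply Lemma \ref{lem:congruences}(ii) to $\kappa_0$ and Lemma \ref{lem:congruences}(i) to $\kappa_1$. With \eqref{eq:mu} this gives $\partial\kappa\in\tau M+\varpi^3M$, so $\partial\kappa\in\varpi^3M$ by Lemma \ref{lem:tau}. For a non-invariant even $m$, the scalar $m(\epsilon)-1=-2$ has valuation two. Hence $\partial_m\kappa\equiv0$ modulo $\varpi$ for these letters as well. \hfill$\Box$

\chapter{Number theoretic aspects: Eisenstein--Kronecker series}

\section{Symmetries coming from Hodge theory}

The Malcev Lie algebras and the completed path spaces of a smooth complex variety carry functorial pro-mixed Hodge structures, compatible with composition of paths \cite{Ha,HZ}. On a curve one may use tangential base points.

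For every real mixed Hodge structure $U$, Deligne \cite{De94} defines operators $\delta^{p,q}$ on $\gr^WU_\C$, for $p,q\geq1$. They have Hodge type $(-p,-q)$, are functorial, and act on tensor products by the Leibniz rule. For a pointed variety they are therefore derivations of the weight-graded Malcev Lie algebra. They commute with pointed maps. Since paths form a torsor, a change of base point modifies them by inner derivations. The Lie algebra they generate is the \emph{Hodge Lie algebra} of the fundamental group. We call their matrix coefficients, in bases defined over $K$, its \emph{real periods}.

Choose base points on the $C_n$ as follows: $P$ on $C_2$, $e(P)$ on $C_N$, a point of the fibre $Y$ on $C_{N+1}$, and any point on the others. Let $\theta_n$ be the action of $\delta^{p,q}$ on $\ft_n\otimes\C$. The compatibilities in (C), (B) and (I) hold by functoriality. For a tangential base point at $0$, the loop around $0$ spans a copy of $\Q(1)$, so it is killed by $\delta^{p,q}$. This gives the remaining condition on $\theta_2(t)$.

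Thus $\delta^{p,q}$ is a symmetry with complex coefficients. Its image under any $K$-linear form $\C\to K$ is a symmetry over $K$. Identifying $\grt_E$ with its image under $\theta\mapsto\theta_2$, we get
\begin{equation}\label{eq:delta}
\delta^{p,q}\in\grt_E\otimes\C.
\end{equation}

\section{The symbols of depth one}

The quotient of the Malcev Lie algebra of $(E-\{0\},z)$ by its second derived subalgebra is the fibre at $z$ of the elliptic polylogarithm. Its real periods were computed by Beilinson and Levin \cite{BL}; see also \cite{Le,Go}. We use their result in the following form.

\smallskip
\emph{Let $z\neq0$ be a torsion point, and let $\chi_z$ be the character of the lattice attached to $z$ by the intersection pairing. For $p,q\geq0$, the operator $\delta^{p+1,q+1}$ acts on $(\ft_2/D^2)\otimes\C$ as a non-zero constant times $G_{p,q}(z)\ad t[x^py^q]$, where}
\[
G_{p,q}(z)=\lim_{s\to0^+}\sum_{\gamma\in\OO-\{0\}}\chi_z(\gamma)\lambda_s(\gamma),\qquad \lambda_s(\gamma)=\gamma^{-p-1}\bar\gamma^{-q-1}|\gamma|^{-2s}.
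\]
Some conventions exchange $p$ and $q$ in this series, which makes no difference below.

\begin{lemma}\label{lem:nonzero}
If $p\equiv q\bmod w$, then $G_{p,q}(P)\neq0$.
\end{lemma}

\begin{proof}
The character $\chi=\chi_P$ is non-trivial and $\epsilon$-invariant, so it factors through $\OO/\varpi$. The function $\lambda_s$ is multiplicative and $\epsilon$-invariant.

Suppose that $p+q$ is even. Then $\lambda_s$ is invariant under all units, and these permute the non-zero classes modulo $\varpi$ transitively. Hence
\[
\sum_\gamma\chi(\gamma)\lambda_s(\gamma)=\frac{N\lambda_s(\varpi)-1}{N-1}\sum_\gamma\lambda_s(\gamma).
\]
If $p+q>0$, then $|N\lambda_0(\varpi)|<1$, and the last sum is a non-zero multiple of an Euler product that converges absolutely at $s=0$. If $p=q=0$, the first factor has a simple zero at $s=0$ and the second has a simple pole.

Suppose that $p+q$ is odd, so that $w=3$ and $\lambda_s$ is odd. The series then equals $\chi(1)-\chi(-1)\neq0$ times the sum of $\lambda_0(\gamma)$ over $\gamma\equiv1\bmod\varpi$. This sum is three times an absolutely convergent Euler product.
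\end{proof}

Elements of $\Der^1$ act trivially on $\ft_2/D^2$. So, for $p\equiv q\bmod w$, the depth one symbol of $\delta^{p+1,q+1}$ has as second component a non-zero multiple of $t[x^py^q]$. Applying a suitable $K$-linear form, we obtain an element
\[
\sigma_{p,q}\in\grt_E\quad\text{of bidegree }(p+1,q+1),\qquad\text{with }\kappa=t[x^py^q].
\]

\section{Freeness and its consequences}

\begin{theorem}\label{thm:main}
The elements $\sigma_{p,q}$, for $p,q\geq0$ and $p\equiv q\bmod w$, freely generate $\grt_E$.
\end{theorem}

\begin{proof}
Fix a bidegree and a depth $d$. Let $G$ be the corresponding space of symbols, that is the corresponding graded piece of $\grt_E$. By Theorem \ref{thm:reduction}, the map $(h,\kappa)\mapsto\kappa$ is injective, so we view $G$ as a subspace of $L$. The lattice $G\cap L_R$ is saturated in $L_R$, and its reduction consists of Lie polynomials in the invariant letters. So $\dim G$ is at most the number of elements of this bidegree and of length $d$ in a Hall basis on the invariant letters.

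Let $F$ be such a Hall monomial. For symbols with $\kappa\in L_R$ we have $h\in\varpi L_R$, so $\bar\vartheta_2$ maps $L_R$ into $\varpi L_R$. By \eqref{eq:bracket} and induction on the length, $F(\sigma)$ has depth at least $d$, and the second component of its symbol lies in $L_R$ and is congruent to $F$ modulo $\varpi$. These symbols are therefore linearly independent, and by the bound they form a basis of $G$. As the depth filtration is finite in each bidegree, the elements $F(\sigma)$ form a basis of $\grt_E$.
\end{proof}

\begin{corollary}\label{cor:hodge}
\begin{itemize}
\item[(i)] The Hodge Lie algebra of $\pi_1(E-\{0\},P)$ equals $\grt_E\otimes\C$. It is freely generated by the $\delta^{p,q}$ with $p\equiv q\bmod w$.
\item[(ii)] The action of $\grt_E\otimes\C$ extends to an action on the weight-graded Malcev Lie algebras of all pointed smooth complex varieties, compatible with all pointed maps.
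\item[(iii)] The real periods of $\pi_1(E-\{0\},P)$ of bidegree $(p,q)$ span a $K$-vector space of dimension at most that of $\grt_E$ in this bidegree. These dimensions are those of a free Lie algebra; for the weight grading,
\[
\sum_{k\geq0}\dim U(\grt_E)_k\;T^k=\frac{(1-T^2)(1-T^w)}{1-2T^2-T^w}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{eq:delta}, the Hodge Lie algebra is contained in $\grt_E\otimes\C$. For $p\equiv q\bmod w$, the element $\delta^{p+1,q+1}$ has the same depth one symbol as $\sigma_{p,q}$, up to a non-zero scalar. So the Hall monomials in these elements also form a basis, which proves (i). Then (ii) follows, since the free generators $\delta^{p,q}$ act functorially on all varieties.

For (iii), expand $\delta^{p,q}$ in a $K$-basis of $\grt_E$. Its matrix coefficients are $K$-linear combinations of the coordinates. The invariant monomials have Hilbert series $(1+T^w)/\big((1-T^2)(1-T^w)\big)$. The generators have $T^2$ times this series, and the formula follows.
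\end{proof}

\section{Concluding remarks and outlook}

The upper bound uses only the spaces $C_n$ with $n\leq N+1$. Truncating Definition \ref{def:grt} there gives the same Lie algebra. Together with Corollary \ref{cor:hodge}(ii), this is a form of Grothendieck's two-level principle for the two curves.

The algebraic and analytic sides can be compared in depth one. For an even invariant monomial $m\neq1$ and $\kappa=t[m]$, equation \eqref{eq:dist} gives
\[
h=-(N-1)\frac{m(\varpi)}{1-m(\varpi)}\,t[m].
\]
The factor is minus the ratio $G_{p,q}(0)/G_{p,q}(P)$ found in the proof of Lemma \ref{lem:nonzero}. So \eqref{eq:dist} is a form, valid in every depth, of the distribution relation for Eisenstein--Kronecker series.

\medskip

Three questions are left open. First, Enriquez's conjecture for the generic curve is not settled here: our contraction comes from an endomorphism of $E$, and has no counterpart in that case. Second, we prove freeness of the action on $\pi_1(E-\{0\},P)$, but we do not determine the outer action, which is the subject of \cite{Is}. It depends on $h$ alone in leading depth, and $h$ vanishes modulo $\varpi$. Third, we expect an analogue of Theorem \ref{thm:main} for the kernel of every power of $\varpi$. It would require a version of Lemma \ref{lem:congruences} over the group algebra of that kernel.

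\end{document}
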